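\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\eps}{\epsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\orth}{\operatorname{orth}}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}~}
\newcommand{\done}{\hfill$\Box$\medskip}

\begin{document}

\title{A backward stable superfast Toeplitz solver,\\
and the instability of the Levinson algorithm}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that every real Toeplitz system of order $n$ can be solved in a backward stable manner in $O(n\log^2n)$ floating point operations. The matrix may be unsymmetric, indefinite or singular. The algorithm is deterministic and uses only the working precision, and its operation count depends neither on that precision nor on the condition number $\kappa$. The constants are large, so the result is a theoretical one. We also answer the two questions left open by Bojanczyk, Brent, de Hoog and Sweet: for positive definite Toeplitz matrices the Levinson algorithm is neither backward nor forward stable. To first order in the unit roundoff $\eps$, and up to powers of $n$, its worst relative residual is $\eps\kappa^{1/2}$ and its worst relative error is $\eps\kappa^{3/2}$.
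\end{abstract}

\section{Introduction}

Let $T$ be a real $n\times n$ Toeplitz matrix, and suppose that the system
\[ Tx=b \tag{1.1} \]
is to be solved in floating point arithmetic with unit roundoff $\eps$. As in \cite{BBHS}, an algorithm is {\em backward stable} if its result $\tilde x$ always satisfies
\[ \|b-T\tilde x\|\le c(n)\,\eps\,\|T\|\,\|\tilde x\| \tag{1.2} \]
for some polynomial $c(n)$. It is {\em forward stable} if $\|x-\tilde x\|\le c(n)\eps\kappa\|\tilde x\|$, where $\kappa=\|T\|\,\|T^{-1}\|$. We ask how fast a backward stable algorithm can be.

Bojanczyk, Brent, de Hoog and Sweet \cite{BBHS} proved that the $O(n^2)$ Bareiss algorithm is backward stable when $T$ is symmetric positive definite. Stable $O(n^2)$ methods for unsymmetric $T$ followed \cite{CS,Gu}. Superfast algorithms, which need $O(n\log^2n)$ operations, have been known since 1980 \cite{BA,BGY,Morf}, but their numerical behaviour is generally poor \cite{Brent}. The variants of Van Barel, Heinig and Kravanja \cite{VHK} and of Stewart \cite{Stewart} do much better in experiments, but have not been proved stable.

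The strongest guarantees so far are for methods which transform $T$ to a Cauchy-like matrix and compress the latter in a hierarchical format \cite{CGSXZ,XXCB,XXG}. Their cost is $O(n\log^2n)$ if the compression tolerance is held fixed. For a tolerance $\eps$, the rank bound of Beckermann, Kressner and Wilber \cite{BKW} is $O(\log n\log(1/\eps))$, and the factorization then takes $O(n\log^2n\,\log^2(1/\eps))$ operations.

In this paper we show that the exact-arithmetic operation count can be combined with stability. Our main result, Corollary~5.1, is a deterministic algorithm which takes $O(n\log^2n)$ operations and returns $\tilde x$ with
\[ \|b-T\tilde x\|=O\bigl(n^{7/2}\eps\,\|T\|\,\|\tilde x\|\bigr) \]
for every Toeplitz matrix $T\ne0$, provided that $\eps\le cn^{-384}$. All constants are absolute. For larger $\eps$, (1.2) holds trivially with a polynomial of high degree. To our knowledge no backward stable algorithm of this cost was known, even for positive definite $T$. The threshold on $\eps$ is far too small for practical use. What matters here is that it involves only $n$, and not $T$.

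Section~2 fixes notation. In Section~3 we invert positive definite matrices of low displacement rank, with an error bounded by $\eps$ times a fixed power of $n\kappa$. The recursion is that of Morf \cite{Morf} and of Bitmead and Anderson \cite{BA}, in the compression-free form of Cardinal \cite{Cardinal} and of Jeannerod and Mouilleron \cite{JM}. We add a Newton correction at every node.

In Sections~4 and~5 we remove the power of $\kappa$. A slightly shifted version of the matrix is written as a product of a {\em fixed} number of structured factors, each conditioned well enough for Section~3. Newton's iteration and continuation in a shift were introduced for Toeplitz-like matrices by Pan \cite{Pan}, with a number of steps that grows with $\kappa$. We also use iterative refinement in the working precision \cite{JW}, and Gu's idea of keeping one generator orthonormal \cite{Gu}. The essential point is that the factors can be computed so accurately that their errors amount to a small backward error in $T$.

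Section~6 concerns the Levinson algorithm. Cybenko \cite{Cybenko} bounded its errors in terms of the reflection coefficients (see also \cite{KC}). Large residuals were observed in \cite{BBHS}, where it was asked whether the scaled residual can be arbitrarily large, and whether the algorithm is stable in either of the senses above. We show that the residual can be arbitrarily large and that both kinds of stability fail, and we find the exact power of $\kappa$ that is lost.

\section{Notation}

The norm $\|\cdot\|$ is the Euclidean or spectral norm, and $X=Y+O(\delta)$ means $\|X-Y\|=O(\delta)$. Arithmetic operations and square roots have relative error at most $\eps$. Overflow and underflow are ignored, and the roots of unity used by the FFT are known to within $O(\eps)$. In Sections~2--5 no terms are neglected, and the implied constants depend only on the number of columns of the generators, which is bounded throughout.

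For matrices of order $m$, let $Z$ be the shift-down matrix, $J$ the reversal matrix, and $\one$ the vector of ones. Put
\[ \Lambda=\tfrac12I+Z+Z^2+\cdots+Z^{m-1},\qquad \nabla A=\Lambda A+A\Lambda^T . \]
Then $\Lambda+\Lambda^T=\one\one^T$ and $J\Lambda J=\Lambda^T$. Since $(I-Z)\Lambda=\frac12(I+Z)$, we have
\[ (I-Z)(\nabla A)(I-Z)^T=A-ZAZ^T. \tag{2.1} \]
Thus the rank of $\nabla A$ is the usual displacement rank, $\nabla$ is invertible, and
\[ \|\nabla A\|\le2m\|A\|,\qquad \|\nabla^{-1}E\|\le4m\|E\|. \tag{2.2} \]
If $U,V$ have columns $u_i,v_i$, and $L(g)$ is the lower triangular Toeplitz matrix with first column $g$, then
\[ \nabla^{-1}(UV^T)=\sum_iL\bigl((I-Z)u_i\bigr)\,L\bigl((I-Z)v_i\bigr)^T . \]
We call $(U,V)$ a {\em generator} of this matrix. Structured matrices are stored only through their generators.

We need two standard results on roundoff.

\head{Products.} A Toeplitz matrix whose distinct diagonals form a vector $t$ can be applied to $x$ in $O(m\log m)$ operations, with error $O(m^{1/2}\log(2m)\,\eps\|t\|\,\|x\|)$. This follows by applying \cite[Theorem~24.2]{Higham} to the three FFTs involved. Hence $\nabla^{-1}(UV^T)$ can be applied in $O(m\log m)$ operations with error
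\[ O\bigl(m^{3/2}\eps\|U\|\,\|V\|\,\|x\|\bigr). \tag{2.3} \]
Products with $\Lambda$ or $\Lambda^T$ are running sums, and have error $O(m^2\eps\|x\|)$.

\head{Orthogonalization.} Let $V$ be $m\times r$ with $r\le m$ bounded, and let $\orth(V)$ be the $m\times r$ factor computed by Householder QR, in $O(m)$ operations. By \cite[Theorem~19.4 and (19.13)]{Higham}, $\orth(V)=Q+O(m\eps)$, where $Q$ has exactly orthonormal columns and $V+\Delta V=QR$ for some $R$. Each column of $\Delta V$ has norm $O(m\eps)$ times that of the same column of $V$. In particular, if $\sigma_{\min}(V)\ge\frac12$, $m\eps\|V\|$ is small and $\|M\|\le1$, then $\|R^{-1}\|=O(1)$ and
\[ \|M\orth(V)\|=O\bigl(\|MV\|+m\eps\|V\|\bigr). \tag{2.4} \]

\section{Recursive Inversion}

Let $\Sigma$ be a fixed symmetric signed permutation matrix. For a matrix $G$ with $m$ rows, write $A=A(G)=\nabla^{-1}(G\Sigma G^T)$. In this section $A$ is positive definite. The matrix $Y=A^{-1}G$ satisfies $\Lambda^TA^{-1}+A^{-1}\Lambda=Y\Sigma Y^T$. Therefore
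\[ A^{-1}=X(Y),\qquad\text{where}\quad X(Y)=J\,A(JY)\,J , \]
and it suffices to compute $Y$.

Partition $A$ and $G$ after row $\lceil m/2\rceil$. Since $\Lambda$ is lower triangular, $A_{11}=A(G_1)$. Let $S$ be the Schur complement of $A_{11}$, and let $E=[-A_{21}A_{11}^{-1},\,I]$. Then $EA=[0,\,S]$, so $E(\nabla A)E^T=\nabla S$. Hence
\[ S=A(G'),\qquad G'=G_2-A_{21}A_{11}^{-1}G_1 . \]
This gives the following algorithm.

\head{Algorithm {\it INVERT}$(G)$:} If $m=1$, return $G/(G\Sigma G^T)$. Otherwise:
\begin{enumerate}
\item $Y_1=\mathit{INVERT}(G_1)$.
\item $G'=G_2-A_{21}Y_1$.
\item $Y_2=\mathit{INVERT}(G')$.
\item $\hat Y=\begin{bmatrix}X(Y_1)(G_1-A_{12}Y_2)\\ Y_2\end{bmatrix}$.
\item Return $\hat Y+X(\hat Y)(G-A\hat Y)$. \done
\end{enumerate}

Blocks of $A$ are applied by padding the operand with zeros. Each node costs $O(m\log m)$ operations, so the total is $O(m\log^2m)$. In exact arithmetic step~5 does nothing. Its purpose is to stop the errors from being multiplied at every level of the recursion.

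We measure the difficulty of a problem by
\[ \nu(G)=\max\bigl\{\|A\|,\ \|A^{-1}\|,\ \|G^TA^{-1}G\|\bigr\}. \]
The spectra of $A_{11}$ and $S$ lie between the extreme eigenvalues of $A$, and $G^TA^{-1}G=G_1^TA_{11}^{-1}G_1+G'^TS^{-1}G'$. Thus
\[ \nu(G_1)\le\nu(G),\qquad \nu(G')\le\nu(G). \tag{3.1} \]
Below, $\omega$ is larger than a suitable constant.

\head{Lemma 3.1} Suppose that $m\le\omega$, $\nu(G)\le\omega$ and $\delta\le\omega^{-4}$. Then $\|G\|,\|Y\|\le\omega$. If $\|\tilde G-G\|\le\delta$, then $\tilde A=A(\tilde G)$ is positive definite and
\[ \tilde A^{-1}\tilde G=Y+O(\omega^4\delta),\qquad \nu(\tilde G)\le\nu(G)+O(\omega^5\delta). \]
If $\|\tilde Y-Y\|\le\delta$, then $X(\tilde Y)=A^{-1}+O(\omega^2\delta)$.

\head{Proof} We have $\|G\|^2\le\|A\|\,\|G^TA^{-1}G\|$ and $\|Y\|^2\le\|A^{-1}\|\,\|G^TA^{-1}G\|$. By (2.2), $\tilde A=A+O(\omega^2\delta)$, and likewise for $X(\tilde Y)$. Hence $\tilde A$ is positive definite and $\tilde A^{-1}=A^{-1}+O(\omega^4\delta)$. The remaining bounds follow from
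\[ \tilde A^{-1}\tilde G-Y=\tilde A^{-1}\bigl(\tilde G-G-(\tilde A-A)Y\bigr). \]
\done

\head{Theorem 3.1} Suppose that $m\le\omega$, $\nu(G)+\lceil\log_2m\rceil\le\omega$ and $\omega^{25}\eps\le1$. Then {\it INVERT}$(G)$ returns $\tilde Y$ with $\|\tilde Y-A^{-1}G\|\le\omega^7\eps$.

\head{Proof} We use induction on $m$. For $m=1$ the error is $O(\omega^4\eps)$. Let $m>1$. By (2.3), each structured product in the algorithm has error $O(\omega^4\eps)$ times the norm of its operand.

By (3.1) and induction, step~1 has error at most $\omega^7\eps$. So step~2 gives $\tilde G'=G'+O(\omega^8\eps)$. Lemma~3.1 shows that $\nu(\tilde G')\le\nu(G)+O(\omega^{13}\eps)\le\nu(G)+1$, so the induction hypothesis applies to $\tilde G'$. With Lemma~3.1 it gives $\tilde Y_2=S^{-1}G'+O(\omega^{12}\eps)$.

In step~4 the operand has norm $O(\omega^2)$ and error $O(\omega^{13}\eps)$, while $X(\tilde Y_1)=A_{11}^{-1}+O(\omega^9\eps)$. Therefore the computed $\hat Y$ is $Y+O(\omega^{14}\eps)$, and $X(\hat Y)=A^{-1}+O(\omega^{16}\eps)$.

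The residual computed in step~5 is $A(Y-\hat Y)+O(\omega^5\eps)$, and has norm $O(\omega^{15}\eps)$. The computed correction is thus
\[ Y-\hat Y+O(\omega^6\eps)+O(\omega^{31}\eps^2)=Y-\hat Y+O(\omega^6\eps). \]
The constant here does not depend on $m$, so for large $\omega$ the final error is at most $\omega^7\eps$.
\done

\section{Shifted Systems}

In this section and the next, matrices have order $N\ge2$. We put
\[ \phi=\eps^{1/128},\qquad \tau=N\eps,\qquad\text{and assume that}\quad N^3\phi\le c_0. \tag{4.1} \]
Here $c_0$ is a sufficiently small constant, chosen after all the others. We begin with a form of iterative refinement.

\head{Lemma 4.1} Let $B$ have singular values in $[\sigma,2]$. Suppose that products $Bx$ are computed with error at most $\rho\|x\|$, where $\eps\le\rho\le\phi\sigma$. Suppose also that, for any $y$, a crude solver returns $d$ with $\|y-Bd\|\le\phi\|y\|$. Then 256 steps of iterative refinement, starting from zero, give $z$ with $\|y-Bz\|=O(\rho\|z\|)$.

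\head{Proof} Let $z_*=B^{-1}y$, let $z_i$ be the iterates, and let $s_i=\|y-Bz_i\|$. Each step gives
\[ s_{i+1}=O\bigl(\phi s_i+\rho\|z_i\|+\eps\|z_{i+1}\|\bigr). \]
Since $\|z_i\|\le\|z_*\|+s_i/\sigma$, it follows that $s_{i+1}\le\phi^{1/2}s_i+O(\rho\|z_*\|)$. Hence $s_{256}\le\eps\|y\|+O(\rho\|z_*\|)=O(\rho\|z_*\|)$. This implies $z=z_*+O(\phi\|z_*\|)$, so $\|z_*\|\le2\|z\|$.
\done

\head{Lemma 4.2} Let $B=\nabla^{-1}(UV^T)$ have singular values in $[\phi^2,2]$, where $\|U\|,\|V\|=O(N)$ and $\|U\|\,\|V\|=O(N^{3/2})$. After $O(N\log^2N)$ operations of preparation, any system $Bz=y$ can be solved in $O(N\log N)$ operations with
\[ \|y-Bz\|=O(N^2\tau\|z\|). \]
The same holds for $B^T$.

\head{Proof} By (2.3), products with $B$ or $B^T$ have error $O(N^2\tau)$ times the norm of the operand. From $\Lambda+\Lambda^T=\one\one^T$ we get
\[ \nabla(BB^T)=U(BV)^T+(BV)U^T-(B\one)(B\one)^T . \]
So $BB^T=A(G)$ for $G=[U,BV,B\one]$ and a suitable $\Sigma$. The computed $\tilde G$ has norm $O(N)$ and error $O(N^4\eps)$. Thus $A(\tilde G)=BB^T+O(N^6\eps)$ and $\nu(\tilde G)=O(N^2\phi^{-4})$.

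By (4.1), Theorem~3.1 applies with $\omega=\phi^{-5}$. It gives a generator of a matrix $X=A(\tilde G)^{-1}+O(\omega^9\eps)$, so $BB^TX=I+O(\phi^{83})$. Evaluating $d=B^TXy$ adds an error $O(\omega^4\eps\|y\|)$, and hence $\|y-Bd\|\le\phi\|y\|$. Now apply Lemma~4.1. For $B^T$, exchange $U$ and $V$.
\done

It is convenient to solve skew-symmetric systems, because a shift bounds their singular values away from zero.

\head{Definition 4.1:} A skew-symmetric matrix $K$ with $\|K\|\le\frac12$ is {\em admissible} if
\begin{description}
\item[(a)] $Kx$ can be computed in $O(N\log N)$ operations with error $O(\tau\|x\|)$, and
\item[(b)] we are given $U$, with a bounded number of columns, such that $\nabla K=UV^T+O(N\tau)$ for some $V$ with $\|U\|\,\|V\|=O(N)$. \done
\end{description}

Compute $\tilde F=\orth([U,\one,K\one])$. (If there are more than $N$ columns, take $\tilde F=I$.) Let $F=\tilde F+O(\tau)$ be the associated matrix with orthonormal columns, let $r$ be its number of columns, and put $\Pi=I-FF^T$. Using $\tilde F$, we can apply $\Pi$ with error $O(\tau)$ times the norm of the operand. The columnwise bound of Section~2, together with the identity $\Lambda^TK+K\Lambda=\one\one^TK+K\one\one^T-\nabla K$, gives
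\[ \|\Pi\one\one^T\|+\|\Pi\nabla K\|+\|\Pi(\Lambda^TK+K\Lambda)\|=O(N\tau). \tag{4.2} \]

For $0\le k\le126$ let $\sigma_k$ be $\phi^k$ rounded to working precision, so that $\sigma_{126}\approx\eps/\phi^2$. Let $\sigma_{127}=C_0N^2\tau$, where the constant $C_0$ is fixed in the proof of Theorem~5.1. Define
\[ P_0=I,\qquad P_k=\sigma_kI+K,\qquad H_k=P_kP_{k-1}^{-1}\qquad(1\le k\le127). \]
These matrices commute, and $P_k=H_k\cdots H_1$. For $k\ge1$ we have $\|P_kx\|^2=\sigma_k^2\|x\|^2+\|Kx\|^2$. Consequently $\|P_k\|\le1$, $\|P_k^{-1}\|\le1/\sigma_k$, and
\[ \text{the singular values of $H_k$ lie in }[\sigma_k/\sigma_{k-1},\,1]. \tag{4.3} \]
Moreover $H_1=P_1$, and
\[ H_{k+1}=I-(\sigma_k-\sigma_{k+1})P_k^{-1}\qquad(k\ge1). \tag{4.4} \]

The algorithm alternates between two tasks. From structured approximations $B_1,\ldots,B_k$ to $H_1,\ldots,H_k$ it builds a stable solver for $P_k$. From that solver and (4.4) it builds $B_{k+1}$. Solvers act column by column, and $B_j^{-1}y$ stands for the solution given by Lemma~4.2.

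\head{Algorithm {\it SOLVE}$(K,b)$:}

\noindent Set $Q_0=\tilde F$, $W=\Lambda P_1^T\tilde F+P_1^T\Lambda^T\tilde F$ and $B_1=\nabla^{-1}(\tilde FW^T)$. For $k=1,\ldots,126$:
\begin{enumerate}
\item Let $S_k$ be the solver for $P_k$ obtained by applying Lemma~4.1 to the crude solver $y\mapsto B_1^{-1}\cdots B_k^{-1}y$. Define a solver $S_k'$ for $P_k^T$ in the same way from the $B_j^T$.
\item Set $\hat Q=\orth\bigl(S_k(P_{k-1}Q_{k-1})\bigr)$ and $Q_k=\orth\bigl(\hat Q-S_k(\Pi P_k\hat Q)\bigr)$.
\item Set $W=\Lambda S_k'(Q_k)+S_k'(\Lambda^TQ_k)$ and
$B_{k+1}=\nabla^{-1}\bigl(\one\one^T-(\sigma_k-\sigma_{k+1})Q_kW^T\bigr)$.
\end{enumerate}
Finally set $x'=S_{126}(b)$ and $z=B_{127}^{-1}x'$, and return
\[ x=S_{126}\bigl(b+(\sigma_{126}-\sigma_{127})z\bigr). \]
\done

The algorithm calls {\it INVERT} a bounded number of times. All its other work consists of a bounded number of steps costing $O(N\log N)$ each. So it takes $O(N\log^2N)$ operations, and each further right-hand side takes $O(N\log N)$.

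\section{Analysis of the Solver}

From now on the symbols in Algorithm {\it SOLVE} denote computed quantities, and $S_0,S_0'$ are the identity. We shall often use the bound
\[ \tau/\sigma_k=O(N\phi^2)\qquad(0\le k\le126). \tag{5.1} \]

\head{Lemma 5.1} Let $K$ be admissible. For $0\le k\le126$ the following hold, with constants independent of $C_0$.
\begin{description}
\item[(a)] For every $y$, $x=S_k(y)$ satisfies $\|y-P_kx\|=O(\tau\|x\|)$. The same holds for $S_k'$ and $P_k^T$.
\item[(b)] $Q_k$ is within $O(\tau)$ of a matrix with orthonormal columns, and $\|\Pi P_kQ_k\|=O(\tau)$.
\item[(c)] $\|B_{k+1}-H_{k+1}\|=O(N^2\tau/\sigma_k)$, and the generator of $B_{k+1}$ obeys the norm bounds of Lemma~4.2.
\end{description}

\head{Proof} For $k=0$, (a) and (b) are clear. Also $W=(\nabla P_1)^TF+O(N\tau)$, so (4.2) gives $\tilde FW^T=\nabla P_1+O(N\tau)$. Then (c) follows from (2.2).

Now let $k\ge1$, and assume the lemma for smaller indices.

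\smallskip{\em Part (a).} For $j\le k$, (c) and (5.1) give $\|B_j-H_j\|=O(N^3\phi^2)\,\sigma_j/\sigma_{j-1}$. By (4.3), Lemma~4.2 applies to $B_j$. Put $y_k=y$, and let $y_{j-1}$ be the computed solution of $B_jy_{j-1}=y_j$. Then
\[ y_j=H_jy_{j-1}+f_j,\qquad \|f_j\|=O(N^2\tau/\sigma_{j-1})\,\|y_{j-1}\|. \]
By (4.3) again, $\|y_{j-1}\|\le(1+O(N^3\phi^2))(\sigma_{j-1}/\sigma_j)\|y_j\|$. Hence $\|y_{j-1}\|=O(\sigma_{j-1}/\sigma_k)\|y\|$ and $\|f_j\|=O(N^3\phi^2)\|y\|$. Since $\|H_j\|\le1$,
\[ \|y-P_ky_0\|=\Bigl\|\sum_{j=1}^kH_k\cdots H_{j+1}f_j\Bigr\|=O(N^3\phi^2)\|y\|\le\phi\|y\|. \]
Lemma~4.1, with $\rho=O(\tau)$ and $\sigma=\sigma_k$, proves (a) for $S_k$. The proof for $S_k'$ is the same.

\smallskip{\em Part (b).} Let $V=S_k(P_{k-1}Q_{k-1})$. By (a),
\[ P_kV=P_{k-1}Q_{k-1}+O\bigl(\tau(1+\|V\|)\bigr). \]
The singular values of $H_k^{-1}$ lie between $1$ and $O(1/\phi)$. Multiplying by $P_k^{-1}$ and using (5.1), we get $\|V\|=O(1/\phi)$ and $V=H_k^{-1}Q_{k-1}+O(N\phi)$. In particular $\sigma_{\min}(V)\ge\frac12$. By induction $\|\Pi P_kV\|=O(\tau/\phi)$, so (2.4) gives $\|\Pi P_k\hat Q\|=O(\tau/\phi)$.

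The correction $D=S_k(\Pi P_k\hat Q)$ therefore has norm $O(\tau/(\phi\sigma_k))=O(N\phi)$, and it satisfies $P_kD=\Pi P_k\hat Q+O(\tau)$. Thus the computed $\hat Q-D$ has singular values in $[\frac12,2]$, and $\Pi P_k(\hat Q-D)=O(\tau)$. A second use of (2.4) proves (b).

\smallskip{\em Part (c).} Write $\sigma=\sigma_k$, $R=P_k^{-1}$ and $M=\nabla R$. Then $\|M\|\le2N/\sigma$ and
\[ M=R\,(\sigma\one\one^T+\Lambda^TK+K\Lambda)\,R . \]
By (4.2), $M=M_0+O(N\tau/\sigma^2)$, where the range of $M_0$ lies in that of $RF$.

Let $Q=Q_k+O(\tau)$ have orthonormal columns. By (b),
\[ RF\,(F^TP_kQ)=Q-R\,\Pi P_kQ=Q+O(\tau/\sigma). \]
This matrix has rank $r$, so its range equals that of $RF$. Hence every unit vector in the range of $RF$ is within $O(\tau/\sigma)$ of the range of $Q$. As $\|M_0\|=O(N/\sigma)$, we conclude that
\[ M=QQ^TM+O(N\tau/\sigma^2). \]

By (a), $S_k'(y)=R^Ty+O(\tau\|y\|/\sigma^2)$. Since $M^TQ=\Lambda R^TQ+R^T\Lambda^TQ$, step~3 gives $W=M^TQ+O(N\tau/\sigma^2)$. Therefore
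\[ Q_kW^T=M+O(N\tau/\sigma^2),\qquad \|W\|=O(N/\sigma). \]
By (4.4), $\nabla H_{k+1}=\one\one^T-(\sigma_k-\sigma_{k+1})M$. So $\nabla(B_{k+1}-H_{k+1})=O(N\tau/\sigma)$, and (2.2) gives the error bound in (c). The two factors of the generator are $[\one,Q_k]$ and $[\one,(\sigma_{k+1}-\sigma_k)W]$, of norms $O(N^{1/2})$ and $O(N)$.
\done

\head{Theorem 5.1} Let $K$ be admissible and assume (4.1). In $O(N\log^2N)$ operations, Algorithm {\it SOLVE} returns $x$ with
\[ \|b-Kx\|=O(N^3\eps\|x\|). \]

\head{Proof} Write $P=P_{126}$, $H=H_{127}$, $d=\sigma_{126}-\sigma_{127}$ and $\eta=N^2\tau/\sigma_{126}\approx N^3\phi^2$. By Lemma~5.1(c), $\|B_{127}-H\|\le C_1\eta$ for a constant $C_1\ge1$ independent of $C_0$. Take $C_0=2C_1$. By (4.3), the singular values of $B_{127}$ lie in $[C_1\eta,2]\subset[\phi^2,2]$. Lemma~4.2 gives
\[ x'=Hz+O(\eta\|z\|), \]
so $\|x'\|=O(\|z\|)$. By Lemma~5.1(a), $\|b\|=O(\|z\|)$, $x'=P^{-1}b+O(\eta\|z\|)$, and
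\[ Px=b+dz+e,\qquad \|e\|=O(\tau)(\|x\|+\|z\|). \]
Since $dP^{-1}=I-H$, these relations give
\[ x=P^{-1}b+z-Hz+P^{-1}e=z+O(\eta)(\|x\|+\|z\|). \]
Hence $\|z\|=O(\|x\|)$ and $x-z=O(\eta\|x\|)$. Finally,
\[ b-Kx=d(x-z)+\sigma_{127}\,x-e . \]
Each term on the right is $O(N^2\tau\|x\|)$, because $d\eta\le N^2\tau$.
\done

We now obtain the main result.

\head{Corollary 5.1} There is an absolute constant $c>0$ and a deterministic algorithm with the following property. If $\eps\le cn^{-384}$, then for every real Toeplitz matrix $T\ne0$ of order $n$ and every $b$, the algorithm takes $O(n\log^2n)$ operations and returns $\tilde x$ with
\[ \|b-T\tilde x\|=O\bigl(n^{7/2}\eps\,\|T\|\,\|\tilde x\|\bigr). \]
Each further right-hand side takes $O(n\log n)$ operations.

\head{Proof} Let $t$ be the vector of the $2n-1$ entries defining $T$. Scale the system so that $\frac18\le\|t\|_1\le\frac12$; any rounding errors in doing so are covered by the stated bound. Then $\frac12\ge\|T\|\ge\|t\|_1/(2\sqrt n)$. Put $N=2n$ and
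\[ K=\begin{bmatrix}0&T\\-T^T&0\end{bmatrix}. \]
Condition (a) of Definition~4.1 holds by Section~2. For condition (b), write $T-ZTZ^T=GH^T$, where the columns of $G$ and $H$ are taken from $e_1$ and the first row and column of $T$. With $y=ZKe_n$,
\[ K-ZKZ^T=\begin{bmatrix}0&GH^T\\-HG^T&0\end{bmatrix}+e_{n+1}y^T-ye_{n+1}^T. \tag{5.2} \]
The right side has the form $U_0V_0^T$, where all columns of $U_0$ and $V_0$ have 1-norm $O(1)$. By (2.1), $\nabla K=UV^T$ with $U=(I-Z)^{-1}U_0$ and $V=(I-Z)^{-1}V_0$. The entries of $U$ and $V$ are running sums of size $O(1)$, computed with error $O(N\eps)$. So $\|U\|,\|V\|=O(N^{1/2})$, and the computed $U$ satisfies (b).

Apply Theorem~5.1 with right-hand side $(b;0)$, and call the result $(u;v)$. Then
\[ \|b-Tv\|+\|T^Tu\|=O(n^3\eps)\,\|(u;v)\|. \tag{5.3} \]
A Toeplitz matrix satisfies $TJ=JT^T$, so $T(v\pm Ju)=Tv\pm JT^Tu$. By the parallelogram law, the longer of the two vectors $v\pm Ju$ has norm at least $\|(u;v)\|$. Let $\tilde x$ be the one whose computed norm is larger. Then $\|b-T\tilde x\|=O(n^3\eps\|\tilde x\|)$, and the result follows because $\|T\|\ge1/(16\sqrt n)$.
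\done

Reversing the rows gives the same result for Hankel matrices. The next corollary covers any bounded displacement rank, and so includes the class treated in \cite{BBHS}.

\head{Corollary 5.2} Let $T$ be given by $T-ZTZ^T=GH^T$, where $G$ and $H$ have $\alpha$ columns. Suppose that $T$ is symmetric, or that $\sigma_{\min}(T)\ge Cn^5\eps\|G\|\,\|H\|$. If $\eps\le cn^{-384}$, then $O(n\log^2n)$ operations give $\tilde x$ with
\[ \|b-T\tilde x\|=O(n^5\eps\|G\|\,\|H\|\,\|\tilde x\|). \]
The constants, including $c$ and $C$, depend only on $\alpha$.

\head{Proof} Scale $G$ and $H$ to have norms of order $1/n$, so that $\|T\|\le n\|G\|\,\|H\|\le\frac12$. The columns in (5.2) again have 1-norm $O(1)$, and $y$ is computed with error $O(\eps)$ in that norm. Thus $K$ is admissible and (5.3) holds. If $T$ is symmetric, take the longer of $v\pm u$. In the other case, (5.3) gives $\|u\|\le\frac12\|(u;v)\|$ for $C$ large enough, and we take $\tilde x=v$.
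\done

\section{The Levinson Algorithm}

In this section $T=(t_{|i-j|})$ is positive definite of order $n+1$, indices start at~$0$, and $T_k$ is the leading submatrix of order $k+1$. The Levinson algorithm sets $p_0=1$, $E_0=t_0$, $x_0=b_0/t_0$, and for $k=1,\ldots,n$ computes
\[ \begin{aligned}
\gamma_k&=-\frac1{E_{k-1}}\sum_{i<k}t_{i+1}p_{k-1,i},&
p_k&=\begin{bmatrix}0\\p_{k-1}\end{bmatrix}+\gamma_k\begin{bmatrix}Jp_{k-1}\\0\end{bmatrix},&
E_k&=(1-\gamma_k^2)E_{k-1},\\
\mu_k&=\frac1{E_k}\Bigl(b_k-\sum_{i<k}t_{k-i}x_{k-1,i}\Bigr),&
x_k&=\begin{bmatrix}x_{k-1}\\0\end{bmatrix}+\mu_kp_k .
\end{aligned} \tag{6.1} \]
In exact arithmetic $T_kp_k=E_ke_k$, $T_kx_k=(b_0,\ldots,b_k)^T$ and $x=x_n$. The sums may be evaluated in any order, and each operation is rounded separately.

The first theorem concerns the rounding errors that actually occur in binary arithmetic. Its proof constructs two right-hand sides which the algorithm cannot tell apart.

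\head{Theorem 6.1} Fix an integer $s\ge3$. For infinitely many $n$ there is a positive definite Toeplitz matrix $T$, with integer entries and $\kappa=\Theta(n^{2s+2})$, which has the following property. In binary arithmetic with rounding to nearest, at every sufficiently high precision, there is a floating point right-hand side for which (6.1) gives
\[ \|b-T\tilde x\|\ge c\,n^{s-2}\,\eps\,\|T\|\,\|\tilde x\|, \]
and there is one for which
\[ \|x-\tilde x\|\ge c\,n^{s-5/2}\,\eps\,\kappa\,\|\tilde x\|. \]
Here $c>0$ depends only on $s$.

\head{Proof} Constants in this proof may depend on $s$. Those in terms written $O(\eps)$ or $O(\eps^2)$ may also depend on $T$.

\smallskip{\em The matrix.} Let $k$ be large and odd, and let $n=2k+1$. Let $C$ be the Toeplitz matrix with symbol $(2-z-z^{-1})^s$, let $a_i=(-1)^i$, and put
\[ T=C+Maa^T, \]
where $M$ is an integer in $[k,2k+1]$ to be chosen. For $m=k$ or $m=n$ define
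\[ y^{(m)}_i=\binom{i+s}s\binom{m-i+s}s,\qquad 0\le i\le m. \]
This is a polynomial in $i$ of degree $2s$, which vanishes at the $s$ integers on either side of $[0,m]$. As $C$ applies $(-1)^s$ times the central difference of order $2s$, we have $C_my^{(m)}=\lambda\one$ with $\lambda=\binom{2s}s$. Also $a^Ty^{(m)}=0$ by symmetry, because $m$ is odd. Hence
\[ T_my^{(m)}=\lambda\one. \tag{6.2} \]

For any vector $p$, the number $p^TCp$ is the squared norm of the coefficients of $(1-z)^sp(z)$, which is at least $\|(I-Z)^sp\|^2$. This gives $\|T^{-1}\|=O(n^{2s})$, and (6.2) gives the reverse inequality. Since $\|T\|=\Theta(n^2)$, we have $\kappa=\Theta(n^{2s+2})$. The same formula shows that $E_k=p_k^TT_kp_k\ge1$.

Let $h=T_k^{-1}e_k=p_k/E_k$. For $M=0$, the difference argument above shows that $h_i$ is a nonzero multiple of $\binom{i+s}s\binom{k-i+s-1}{s-1}$, so no entry of $h$ vanishes. By the Sherman--Morrison formula, each entry of $h$ is an affine function of $M$ divided by a positive one. It therefore vanishes for at most one $M$. There are $k+1$ entries and $k+2$ values of $M$, so we can choose $M$ such that no entry vanishes.

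By (6.2), $\one^Th=\binom{k+s}s/\lambda$. Hence $|h_i|\ge cn^{s-1}$ for some $i$, which we now fix. We have $i<k$, because $h_k=1/E_k\le1$.

\smallskip{\em The right-hand sides.} Let $x=e_{k+s}+e_{k+s+1}$ and $b=Tx=Cx$. Then $b_l=0$ for $l<k$, and $b_k=\pm1$. Let $v$ be $Te_i$ with the entries after the $k$th set to zero. Choose a power of two $\beta$ with $|h_i|/8<\beta\le|h_i|/4$, and put
\[ \Delta=\beta\eps,\qquad b'=b+\Delta v . \]
Since $\beta\ge2$ and $v$ has integer entries, $b$ and $b'$ are floating point vectors at high precision.

With right-hand side $b$ we have $\tilde x_{k-1}=0$, and $\tilde x_k$ is the rounded product $\tilde\mu_k\tilde p_k=\pm h+O(\eps)$.

With right-hand side $b'$, steps $0,\ldots,k-1$ solve a system whose solution is $\Delta e_i$. They give $\tilde x_{k-1}'=\Delta e_i+O(\eps^2)$. The numerator of $\mu_k$ is then the sum of $b_k'=b_k+\Delta t_{k-i}$, one term $-\Delta t_{k-i}+O(\eps^2)$, and terms of size $O(\eps^2)$. Any partial sum that includes $b_k'$ is within $O(\eps^2)$ of $b_k'$ or of $b_k$, and is rounded to that number. So the computed numerator is exactly $b_k$, and $\tilde\mu_k$ is the same as before.

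A floating point number $w$ is unchanged by adding a number of modulus less than $\eps|w|/2$. No entry of $h$ is zero, and $\Delta\le\eps|h_i|/4$. Hence adding $\tilde x_{k-1}'$ changes no entry of the rounded product $\tilde\mu_k\tilde p_k$, and $\tilde x_k'=\tilde x_k$. The remaining entries of $b$ and $b'$ agree. The two runs therefore return the same vector $\tilde x=x+O(\eps)$.

\smallskip{\em The errors.} The two residuals differ by $\Delta v$, and $\|v\|\ge t_0\ge M$. So one of them has norm at least $cn^s\eps$. Since $\|T\|=O(n^2)$ and $\|\tilde x\|\le2$, this proves the first claim.

The two exact solutions differ by $\Delta T^{-1}v$. With $y=y^{(n)}$, (6.2) gives
\[ \lambda\one^TT^{-1}v=y^Tv=\sum_{l\le k}y_lC_{li}+(-1)^iM\sum_{l\le k}(-1)^ly_l . \]
The first sum is $O(n^{2s})$. The first and second differences of $y$ are $O(n^{2s-1})$ and $O(n^{2s-2})$. Grouping the terms of the second sum in pairs, we find that it equals $-y_k/2+O(n^{2s-1})$, and $y_k=\Theta(n^{2s})$. Hence $\|T^{-1}v\|\ge cn^{2s+1/2}$. One of the two errors is therefore at least $cn^{3s-1/2}\eps$, which proves the second claim.
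\done

The matching upper bound is a first order result, as are the bounds in \cite{BBHS}.

\head{Theorem 6.2} For every positive definite Toeplitz matrix $T$ and every $b$, algorithm (6.1) gives
\[ \|b-T\tilde x\|\le\bigl(O(n^5\kappa^{1/2}\eps)+O_T(\eps^2)\bigr)\,\|T\|\,\|x\|, \]
where the first implied constant is absolute.

\head{Proof} We omit second order terms. Identify vectors with polynomials in $z$, and let $^*$ denote reversal of a vector. The pair $(p_k,p_k^*)$ is a solution of
\[ \begin{bmatrix}u_k\\v_k\end{bmatrix}=\begin{bmatrix}z&\gamma_k\\\gamma_kz&1\end{bmatrix}\begin{bmatrix}u_{k-1}\\v_{k-1}\end{bmatrix}. \tag{6.3} \]
For $j\le k$, let $A_{jk},B_{jk}$ be the polynomials such that $u_k=A_{jk}u_j+B_{jk}v_j$ for every solution of (6.3).

\smallskip{\em Propagation of residuals.} Let $r_k=T_k\tilde p_k-\tilde E_ke_k$ and $s_k=T_k\tilde x_k-(b_0,\ldots,b_k)^T$. Substituting the computed form of (6.1) gives $r_0=0$ and
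\[ \begin{aligned}
r_k&=zr_{k-1}+\gamma_kr_{k-1}^*+\ell_k,\qquad \|\ell_k\|=O(n\eps\|T\|\,\|p_{k-1}\|),\\
s_k&=s_{k-1}+\mu_kr_k+O\bigl(n\eps\|T\|(\|x\|+\|x_{k-1}\|+\|x_k\|)\bigr).
\end{aligned} \]
The term $\ell_k$ is $T_k$ times the rounding error in forming $\tilde p_k$, plus a first and a last entry due to the errors in $\tilde\gamma_k$ and $\tilde E_k$. Since $x_k$ is a $T$-orthogonal projection of $x$, we have $\|x_k\|\le\kappa^{1/2}\|x\|$. Hence
\[ s_n=\sum_{j=1}^n(\alpha_j\ell_j+\beta_j\ell_j^*)+O(n^2\kappa^{1/2}\eps\|T\|\,\|x\|), \tag{6.4} \]
where $\alpha_j=\sum_{k\ge j}\mu_kA_{jk}$ and $\beta_j=\sum_{k\ge j}\mu_kB_{jk}$.

\smallskip{\em Bounds on $\alpha_j$ and $\beta_j$.} Extend $t_0,\ldots,t_n$ to an infinite positive definite sequence, and form the Laurent series $t=\sum t_{|i|}z^i$. Let $f_k$ be the part of $tp_k$ with negative powers, and $g_k$ the part of $tp_k^*$ with nonpositive powers. By the Cauchy--Schwarz inequality their coefficients are at most $(t_0E_k)^{1/2}$ in modulus. For $k\ge1$ the series $tp_k$ has no constant term, so $(f_k,g_k)$ also solves (6.3). Taking determinants gives $p_kg_k-p_k^*f_k=E_kz^k$, and therefore
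\[ E_jz^jA_{jk}=g_jp_k-p_j^*f_k,\qquad E_jz^jB_{jk}=p_jf_k-f_jp_k . \]
The terms containing $f_k$ have only powers below $j$. Moreover $\sum_{k\ge j}\mu_kp_k=x-x_{j-1}$, and $x_{j-1}$ has degree less than $j$. So $E_jz^j\alpha_j$ and $E_jz^j\beta_j$ are the parts of $g_jx$ and $-f_jx$ with powers at least $j$. At most $n+1$ coefficients of $g_j$ or $f_j$ contribute, whence
\[ \|\alpha_j\|,\ \|\beta_j\|\le(n+1)(t_0/E_j)^{1/2}\|x\|. \tag{6.5} \]

\smallskip{\em A bound on $p_{j-1}$.} Write $p=p_{j-1}$ and $E=E_{j-1}$. The vectors $p^*\pm zp$ have values $2E(1\mp\gamma_j)$ in the quadratic form of $T_j$. Let $q$ be the one with the smaller value, which is at most $2E_j$, and let $q'$ be the other. Then $\|q\|^2\le2E_j\|T^{-1}\|$ and $\|q'\|\le2\|p\|$. Let $X$ be $T_{j-1}^{-1}$ bordered by a zero last row and column. The Gohberg--Semencul formula states that
\[ E\,(X-ZXZ^T)=p^*p^{*T}-(Zp)(Zp)^T=\tfrac12(qq'^T+q'q^T). \]
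Consequently $\|p\|^2\le E\|X\|\le(j+1)\|q\|\,\|q'\|$, and so
\[ \|p_{j-1}\|=O\bigl(n(E_j\|T^{-1}\|)^{1/2}\bigr). \tag{6.6} \]

By (6.5) and (6.6), each of the $n$ terms in the sum (6.4) is $O(n^{7/2}\kappa^{1/2}\eps\|T\|\,\|x\|)$. This proves the theorem.
\done

The error is at most $\|T^{-1}\|$ times the residual, and $s$ in Theorem~6.1 is arbitrary. We therefore have the following result.

\head{Corollary 6.1} For positive definite Toeplitz matrices the Levinson algorithm is neither backward nor forward stable. To first order in $\eps$,
\[ \frac{\|b-T\tilde x\|}{\|T\|\,\|\tilde x\|}=O(n^5\kappa^{1/2}\eps),\qquad \frac{\|x-\tilde x\|}{\|\tilde x\|}=O(n^5\kappa^{3/2}\eps). \]
Neither exponent of $\kappa$ can be reduced, whatever polynomial is put in place of $n^5$.
\done

\section{Conclusions}

Backward stability is compatible with an operation count of $O(n\log^2n)$ for all Toeplitz systems. The proof has two independent parts. A correction at each node keeps the loss of accuracy in recursive inversion to a fixed power of $n\kappa$. A bounded number of shifts then removes that power, without recourse to extended precision.

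The Levinson algorithm, in contrast, can lose half as many digits again as the conditioning of the problem warrants. The examples have $\eps\kappa$ as small as we please, so this loss is not a symptom of numerical singularity.

Algorithm {\it SOLVE} has not been implemented, and we have not tried to optimize its constants. It remains open whether the same guarantee can be had from an algorithm that is competitive at the usual precisions, and whether it extends to Toeplitz least squares problems. The examples of Theorem~6.1 use general right-hand sides, so they leave open the sharp exponents for the Yule--Walker equations.

\end{document}
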